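# Asymptotic stability of solitary waves for the fractional KdV and intermediate long wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solitary waves of the fractional KdV equation $u_t-|D|^\alpha u_x+uu_x=0$ are asymptotically stable in the energy space in the whole subcritical range $\frac12<\alpha<2$. We prove the same for the intermediate long wave equation at every depth and speed. The main new ingredient is that the linearized flow has no nonzero embedded eigenvalues.

## 1. Introduction

We consider real solutions of
$$u_t=\partial_x\big(Mu-\tfrac12u^2\big),\qquad x\in\mathbb R,\tag{1}$$
where $M$ is the Fourier multiplier with one of the following symbols.

* **(F)** $m(\xi)=|\xi|^\alpha$ with $\frac12<\alpha<2$. This is the fractional KdV, or dispersion generalized Benjamin–Ono, equation.
* **(I)** $m(\xi)=\xi\coth\xi-1$. This is the intermediate long wave (ILW) equation, with the depth scaled to 1. In this case we set $\alpha=1$.

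The energy space is $X=H^{\alpha/2}(\mathbb R)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product, and $\langle x\rangle=(1+x^2)^{1/2}$. The Fourier transform is unitary. The mass and energy are
$$P(u)=\tfrac12\|u\|^2,\qquad E(u)=\tfrac12\langle Mu,u\rangle-\tfrac16\int u^3 .$$

For each $c>0$ there is a solitary wave $Q_c(x-ct)$, where
$$MQ_c+cQ_c=\tfrac12Q_c^2.$$
In case (F), $Q_c(x)=cQ_1(c^{1/\alpha}x)$ is the ground state of Frank and Lenzmann [FL]. In case (I) it is Joseph's wave [J]:
$$Q_c(x)=\frac{2\theta\sin\theta}{\cosh\theta x+\cos\theta},\qquad c=1-\theta\cot\theta,\qquad 0<\theta<\pi.\tag{2}$$
The linearized operator is $L_c=M+c-Q_c$.

### Previous results

These waves are orbitally stable. See [W, FL, LPS, A] for (F), where the results for small $\alpha$ are conditional on the existence of solutions, and [AB] for (I). For $\frac13<\alpha<\frac12$ the ground states are linearly unstable [KS, A].

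Asymptotic stability is known for two integrable exponents.

* For KdV ($\alpha=2$) it is due to Pego and Weinstein [PW] and, in the energy space, to Martel and Merle [MM].
* For Benjamin–Ono ($\alpha=1$) it is due to Kenig and Martel [KM], whose spectral analysis uses the explicit soliton. Integrable methods have recently given soliton resolution [GGM] and asymptotic stability of multisolitons in $L^2$ [BKV] for this equation.

For nonintegrable fractional dispersion, the closest result is the Liouville theorem of Kenig, Martel and Robbiano [KMR]. It concerns the $L^2$-critical nonlinearity and is obtained by perturbation for $\alpha$ close to 2. To my knowledge, asymptotic stability was open in case (F) for every $\alpha\neq1$, and in case (I) for every speed.

### New results

We work with *energy solutions*, defined in Section 4. Every $u_0\in X$ has a global energy solution (Lemma 4). Any solution that is a limit of smooth solutions in $C([0,T];X)$ for all $T$ is an energy solution. This includes those given by the well-posedness theories [HIKK, MV, MPV]. Uniqueness is not needed.

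**Theorem 1.** *Assume (F) or (I), and let $0<\beta<c_0$. There are $\varepsilon_0,C>0$ with the following property. Let $u$ be an energy solution with $\varepsilon:=\|u(0)-Q_{c_0}\|_X\le\varepsilon_0$. Then there are $C^1$ functions $a(t),c(t)$ such that $w(t)=u(t,\cdot+a(t))-Q_{c(t)}$ satisfies*
$$\sup_{t\ge0}\big(\|w\|_X+|c-c_0|\big)\le C\varepsilon,\qquad \int_0^\infty\Big(\|\langle x\rangle^{-3/4}w\|_X^2+|\dot c|+|\dot a-c|^2\Big)dt\le C\varepsilon^2.\tag{3}$$
*Moreover there is $c_+>0$ such that, as $t\to\infty$, we have $c(t)\to c_+$, $\dot a(t)\to c_+$, and*
$$u(t,\cdot+a(t))\rightharpoonup Q_{c_+}\ \text{in }X,\qquad \|u(t)-Q_{c_+}(\cdot-a(t))\|_{L^2(x>\beta t)}\to0.$$

**Theorem 2.** *Assume (F) or (I). If $c>0$, $\lambda\in\mathbb R\setminus\{0\}$, and $w\in L^2(\mathbb R;\mathbb C)$ solves $\partial_xL_cw=i\lambda w$, then $w=0$.*

### Method and credit

Our nonlinear argument shares two tools with Zhang's treatment of a Benjamin–Ono soliton in a slowly varying potential [Z]. There the remainder is controlled by $E+cP$ at the modulated speed $c$. The interaction of the nonlocal dispersion with a slowly varying function is controlled by a kernel estimate and Schur's test, following [KM]. Here the slowly varying function is a virial weight, as in [MM, HZ]. Estimates related to our Lemma 3 appear in [KMR, E].

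Two further ingredients give control for all time.

First, we prove Theorem 2 using the dual variable $v=L_cw$ of Martel [M] and [KM]. For $\alpha\ge1$, the virial identity with weight $x$ closes by a Cauchy–Schwarz argument. For $\alpha<1$ we use a cubic weight chosen in terms of the eigenfunction. No formula for the fractional ground state is needed.

Second, a time average, as in the RAGE theorem, converts Theorem 2 into a finite-rank correction that makes the virial functional monotone.

## 2. The solitary waves

We omit the subscript $c$ when it is fixed. We use the following known facts, from [FL] in case (F), and from (2) and [AB] in case (I).

* **(S1)** $Q\in H^\infty$ is even, positive and decreasing in $|x|$. Also $Q+|xQ'|\lesssim\langle x\rangle^{-1-\alpha}$, locally uniformly in $c$.
* **(S2)** $L$ has exactly one negative eigenvalue, which is simple. Its kernel is spanned by $Q'$, and its essential spectrum is $[c,\infty)$.

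Interpolating between the decay of $Q'$ and the boundedness of $Q'''$ gives $|Q''|\lesssim\langle x\rangle^{-(1+\alpha)/2}$.

The map $c\mapsto Q_c$ is $C^1$ into every $H^k$. In case (F) this holds because $(M+c)(xQ')=xQQ'+\alpha MQ$ implies $xQ'\in H^\infty$. Put
$$S=\partial_cQ_c,\qquad W=-xQ'\ge0.$$
Differentiating and integrating the profile equation gives
$$LQ'=0,\qquad LS=-Q,\qquad LQ=-\tfrac12Q^2,\qquad LQ''=(Q')^2,\qquad \int Q^2=2c\int Q.$$
Also $\int W=\int Q$.

In case (F), $\int Q_c^2=c^{2-1/\alpha}\int Q_1^2$. In case (I), $\int Q_c=4\theta$ and $\int Q_c^2=8c\theta$, and $dc/d\theta>0$. So $\langle S,Q\rangle>0$ in both cases.

Suppose $N:=-\langle L\varphi,\varphi\rangle>0$. By (S2), $L$ is nonnegative on the $L$-orthogonal complement of $\varphi$. Hence
$$\langle Lv,v\rangle\ge-\frac{|\langle v,L\varphi\rangle|^2}{N}\qquad\text{for all complex }v\in X.\tag{4}$$

Taking $\varphi=S$ shows that $L\ge0$ on $Q^\perp$. A null vector $w$ of this restricted form satisfies $Lw\in\operatorname{span}Q$. It therefore lies in $\operatorname{span}(S,Q')\cap Q^\perp=\operatorname{span}Q'$. Since the essential spectrum is positive, we obtain the usual coercivity, locally uniformly in $c$:
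$$\langle Lw,w\rangle\gtrsim\|w\|_X^2\qquad\text{on }Y:=\{w\in X:\ \langle w,Q\rangle=\langle w,Q'\rangle=0\}.\tag{5}$$

## 3. Proof of Theorem 2

Let $\omega(\xi)=\xi(m(\xi)+c)$. The eigenvalue equation is
$$(\omega-\lambda)\hat w=\xi\,\widehat{Qw}.$$
Since $\hat Q$ is real, the real and imaginary parts of $\hat w$ solve the same equation. We may therefore assume that $\hat w$ is real.

### Step 1. Regularity and decay

Since $\omega'\ge c$, the function $\omega-\lambda$ has a single zero $\xi_0$, which is simple and nonzero. The multiplier $\xi/(\omega-\lambda)$ is $C^2$ away from $\xi_0$, including at $\xi=0$, and $\omega$ is smooth near $\xi_0$. The multiplier and its first two derivatives are $O(|\xi|^{-\alpha})$ at infinity. Iterating the equation gives $w\in H^\infty$.

Suppose $\hat w\in H^s$ with $s\ge0$. By (S1), $\widehat{Qw}\in H^{s+1+\alpha}$. This function vanishes at $\xi_0$, because $\hat w\in L^2$. By Hardy's inequality, division by $\xi-\xi_0$ then costs one derivative. So $\hat w\in H^{\min(s+\alpha,2)}$, and iteration gives $\hat w\in H^2$.

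Put $v=Lw$ and $F=\hat v$. Then $v'=i\lambda w$, the function $F$ is real, and
$$(\omega-\lambda)F=G,\qquad G:=\lambda\widehat{Qw}=\widehat{-iQv'}\in H^3.$$
Since $i\lambda\langle w,Q\rangle=-\langle w,LQ'\rangle=0$, we have
$$\langle v,S\rangle=0,\qquad G(0)=F(0)=0.\tag{6}$$

It follows that $F\in H^2$: near $\xi_0$ use Hardy's inequality, and near $0$ use $G=O(|\xi|)$. Also $\omega F,\omega F',\omega F''\in L^2$. These facts justify the integrations by parts below.

### Step 2. The weight $x$

We compute $2\int GF'$ in two ways. Directly, it equals $-\int\omega'F^2$. By Plancherel, it equals $2\operatorname{Re}\int xQv'\bar v=-\int(xQ)'|v|^2$. Therefore
$$\langle Lv,v\rangle+\int W|v|^2+\int\xi m'(\xi)F^2=0.\tag{7}$$

### Step 3. Case (F) with $\alpha\ge1$, and case (I)

Suppose there is a real $\varphi$ with
$$W+L\varphi\in\operatorname{span}S,\qquad N=-\langle L\varphi,\varphi\rangle\ge\int Q.\tag{8}$$
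By (6), $\langle v,L\varphi\rangle=-\langle v,W\rangle$. Then (4) and Cauchy–Schwarz give
$$\langle Lv,v\rangle\ge-\frac{|\langle v,W\rangle|^2}{N}\ge-\frac{\int W}{N}\int W|v|^2\ge-\int W|v|^2.$$
Since $\xi m'(\xi)>0$ for $\xi\ne0$, identity (7) forces $F=0$, and so $w=0$. It remains to find $\varphi$.

In case (F), scale to $c=1$. Then $\alpha S=\alpha Q-W$. For $\varphi=\alpha S$ we get $W+L\varphi=-\alpha S$ and
$$N=\alpha^2\Big(1-\frac1{2\alpha}\Big)\int Q^2=\alpha(2\alpha-1)\int Q.$$
Thus (8) holds for $\alpha\ge1$.

In case (I), let $b=\theta\,dc/d\theta=\theta^2+c^2-c>0$. Differentiating (2) gives
$$bS=(2-c)Q+\tfrac12Q^2-W.\tag{9}$$
For $\varphi=(2-c)S+Q$ we get $W+L\varphi=-bS$. We also have
$$\langle S,Q\rangle=4\theta\Big(1+\frac cb\Big),\qquad \langle S,\tfrac12Q^2\rangle=-\langle LS,Q\rangle=8c\theta.$$
Pairing (9) with $Q$ gives $\frac12\int Q^3=4\theta(\theta^2+3c^2-3c)$. Hence
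$$N=(2-c)^2\langle S,Q\rangle+16(2-c)c\theta+\tfrac12\int Q^3=4\theta\Big(\frac{(2-c)^2c}{b}+4+c+\theta^2\Big).$$
This exceeds $4\theta=\int Q$, so (8) holds.

### Step 4. Case (F) with $\alpha<1$

We now compute $2\int G'F''$ in two ways. By Plancherel it equals
$$2\operatorname{Re}\int x^3Qv'\bar v=-\int(x^3Q)'|v|^2.$$
Directly, it equals
$$2\int\omega'FF''-\int\omega'(F')^2=-3\int\omega'(F')^2+\int\omega'''F^2.$$
Here $\omega'''=-\alpha(1-\alpha^2)|\xi|^{\alpha-2}$ for $\xi\neq0$. By (6), $F=O(|\xi|)$, so the last integral converges and there is no boundary term at $0$. Thus
$$(1+\alpha)\int|\xi|^\alpha(F')^2+\frac{\alpha(1-\alpha^2)}3\int|\xi|^{\alpha-2}F^2+\int x^2\Big(c-Q+\frac W3\Big)|v|^2=0.\tag{10}$$

Choose a real pair $(p,q)\ne(0,0)$ with $\int(pF'+qF)\hat Q=0$. The function $z=(q-ipx)v\in X$ has $\hat z=pF'+qF$, so $z\perp Q$ and $\langle Lz,z\rangle\ge0$.

Write $|\cdot|_*$ and $(\cdot,\cdot)_*$ for the norm and inner product of $L^2(|\xi|^\alpha d\xi)$, and set
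$$f=pF',\qquad g=qF,\qquad h=pF/\xi.$$
The inequality $\langle Lz,z\rangle\ge0$ reads
$$\int(c-Q)(p^2x^2+q^2)|v|^2\ge-|f+g|_*^2.$$
Add $p^2$ times (10) to $q^2$ times (7). Using this inequality and $W\ge0$, we get
$$0\ge\alpha|f|_*^2+\alpha|g|_*^2-2(f,g)_*+\frac{\alpha(1-\alpha^2)}3|h|_*^2.$$

Integration by parts gives $(f,g)_*=-\frac\alpha2(h,g)_*$, and so
$$-2(f,g)_*=-2\alpha^2(f,g)_*+\alpha(1-\alpha^2)(h,g)_*.$$
Substituting and completing squares,
$$0\ge\alpha|f-\alpha g|_*^2+\alpha(1-\alpha^2)\Big(|g+\tfrac12h|_*^2+\tfrac1{12}|h|_*^2\Big).$$
Since $\alpha<1$, we conclude that $g=h=0$. As $(p,q)\neq(0,0)$, this gives $F=0$, and so $w=0$. ∎

## 4. Slowly varying weights and energy solutions

For $A\ge1$ define
$$\zeta_A(x)=\langle x/A\rangle^{-3/4},\qquad \Phi_A(x)=\int_0^x\zeta_A^2,\qquad K_A(w)=-2\langle\Phi_Aw,\partial_xMw\rangle.$$
Then $|\Phi_A|\le\min(|x|,CA)$. Let $\ell(\xi)=\xi m(\xi)$. We have $\ell'\ge m\ge0$ and $1+\ell'\simeq1+m\simeq\langle\xi\rangle^\alpha$.

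**Lemma 3.** *With $z=\zeta_Aw$,*
$$\big|K_A(w)-\langle\ell'(D)z,z\rangle\big|\le CA^{-\alpha}\|z\|^2.$$
*In particular, $K_A$ extends to a bounded quadratic form on $X$, uniformly in $A$.*

*Proof.* Take $w\in C_c^\infty$. Let $k$ be the odd distributional kernel of $\partial_xM$. Then $k_1=-xk$ is the kernel of $\ell'(D)$, and $k_2=x^2k_1$ is the kernel of $-\ell'''(D)$.

The distribution $k_2$ is a function with $|k_2(x)|\lesssim|x|^{1-\alpha}$. In case (F) it is even and homogeneous of degree $1-\alpha>-1$. In case (I), $\ell'''$ is a Schwartz function.

Put $\Phi_A[x,y]=(\Phi_A(x)-\Phi_A(y))/(x-y)$. After symmetrization, the difference to be estimated is
$$\iint k_1(x-y)\big(\Phi_A[x,y]-\zeta_A(x)\zeta_A(y)\big)w(x)w(y)\,dx\,dy.$$
The bracket is $(x-y)^2$ times a smooth function, so this is an ordinary integral against $k_2$. By scaling, it suffices to show that
$$H(x,y)=|x-y|^{-1-\alpha}\left|\frac{\Phi_1[x,y]}{\zeta_1(x)\zeta_1(y)}-1\right|$$
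is the kernel of a bounded operator on $L^2$.

Let $\rho=\langle x\rangle+\langle y\rangle$. Where $|x-y|\le\rho/4$, Taylor's formula gives $H\lesssim|x-y|^{1-\alpha}\rho^{-2}$. Schur's test applies there because $\alpha<2$.

Where $|x-y|>\rho/4$, the boundedness of $\Phi_1$ gives $H\lesssim\rho^{-1/2-\alpha}$. This kernel is Hilbert–Schmidt because $\alpha>\frac12$. ∎

**Definition.** An *energy solution* is a distributional solution $u\in C([0,\infty);L^2)\cap L^\infty([0,\infty);X)$ of (1) with the following properties.

1. $P(u(t))=P(u(0))$ and $E(u(t))\le E(u(0))$ for all $t$.
2. For every $A\ge1$ and every $C^1$ function $y(t)$, the translate $\tilde u=u(t,\cdot+y(t))$ satisfies
$$\frac d{dt}\int\Phi_A\tilde u^2\le-K_A(\tilde u)+\int\zeta_A^2\Big(\tfrac23\tilde u^3-\dot y\,\tilde u^2\Big).\tag{11}$$

Differential inequalities are understood in integrated form between any two times. Smooth solutions satisfy both conditions with equality. By Lemma 3, so do their limits in $C([0,T];X)$.

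We will use the Gagliardo–Nirenberg inequality
$$\int|u|^3\lesssim\|u\|^{3-1/\alpha}\|u\|_X^{1/\alpha},\qquad\text{where }1/\alpha<2.\tag{12}$$

**Lemma 4.** *Every $u_0\in X$ is the initial value of an energy solution.*

*Proof.* Replace $M$ by $M+\delta\partial_x^4$. Choose $u_0^\delta\in H^\infty$ with $u_0^\delta\to u_0$ in $X$ and $\delta\|\partial_x^2u_0^\delta\|^2\to0$. The classical energy method gives a smooth solution $u^\delta$, which persists as long as its $H^2$ norm is bounded.

Conservation of $P$ and of $E+\frac\delta2\|u_{xx}\|^2$, together with (12), gives
$$\|u^\delta\|_X^2+\delta\|u^\delta_{xx}\|^2\le C.$$
So $u^\delta$ is global. It satisfies (11) with equality once we add the term
$$\delta\int\big(-5\Phi_A'\tilde u_{xx}^2+5\Phi_A'''\tilde u_x^2-\Phi_A^{(5)}\tilde u^2\big).$$
This term is uniformly bounded, and it is at most $C\delta^{1/2}$.

Apply this identity with $y=\pm r$. For
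$$\chi(x)=1-\frac{\Phi_A(x+r)-\Phi_A(x-r)}{\|\zeta_A\|^2}$$
we get $|\frac d{dt}\int\chi(u^\delta)^2|\le C/A$. We have $0\le\chi\le1$, and $\chi\to1$ as $|x|\to\infty$. Also $\chi\to0$ locally uniformly as $r\to\infty$. Choosing first $A$ and then $r$ large shows that the $L^2$ tails of $u^\delta$ are uniformly small on bounded time intervals.

Since $\partial_tu^\delta$ is bounded in $H^{-3}$, the Rellich and Arzelà–Ascoli theorems give a subsequence converging in $C([0,T];L^2)$ for every $T$. By (12) it also converges in $C([0,T];L^3)$. The forms $\langle Mu,u\rangle$ and, by Lemma 3, $K_A$ are lower semicontinuous under this convergence. By Fatou's lemma, the limit is an energy solution. ∎

## 5. A finite-rank corrector

Define
$$\|w\|_{\rm loc}^2=\int\langle x\rangle^{-1-\alpha}w^2.$$
Let $\Pi$ be the $L^2$-orthogonal projection onto $(Q')^\perp$, and put
$$Bf=-L\partial_x\Pi f=-Lf'+\frac{\langle f,Q'\rangle}{\|Q'\|^2}(Q')^2.$$
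The operator $B$ is bounded from $H^3$ to $L^2$. The proof of Lemma 3 shows that $|k(x)|\lesssim|x|^{-2-\alpha}$ for $x\neq0$. Hence $|Bf|\lesssim\langle x\rangle^{-1-\alpha}$ when $f\in C_c^\infty$.

**Lemma 5.** *For each $\eta>0$ there are real $f_1,\dots,f_n\in C_c^\infty$ such that*
$$R(w):=\|w\|_{\rm loc}^2+2\sum_j\langle w,f_j\rangle\langle w,Bf_j\rangle\le\eta\|w\|_X^2\qquad\text{for all }w\in Y.$$

*Proof.* **The linear flow.** The operator $\partial_xL$ is a skew-adjoint Fourier multiplier plus a first-order differential operator with smooth real coefficients. By the energy method, it generates a strongly continuous group $V(t)$ on every $H^s$, $s\in\mathbb R$.

This group fixes $Q'$ and conserves $\langle w,Q\rangle$ and $\langle Lw,w\rangle$. Therefore $U(t)=\Pi V(t)$ is an orthogonal group on $Y$ for the inner product $(w_1,w_2)_Y=\langle Lw_1,w_2\rangle$. By (5), the corresponding norm is equivalent to that of $X$.

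The complexification of $U$ has no eigenvector. Indeed, an eigenvector would solve
$$\partial_xLw=i\lambda w+\kappa Q',\qquad\lambda\in\mathbb R.$$
If $\lambda\ne0$, Theorem 2 applied to $w+\kappa Q'/(i\lambda)$ gives $w\in\operatorname{span}Q'$, so $w=0$. If $\lambda=0$, then $Lw=\kappa Q$, so $w\in\operatorname{span}(S,Q')$. Since $\langle S,Q\rangle\ne0$, again $w=0$.

**Averaging.** Fix $e\in C_c^\infty$, and choose $g\in Y$ with $\langle w,e\rangle=(w,g)_Y$ for $w\in Y$. The quadratic form
$$w\mapsto\frac1\tau\int_0^\tau\langle U(s)w,e\rangle^2ds$$
is represented on $Y$ by an operator with squared Hilbert–Schmidt norm
$$\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau(U(s-s')g,g)_Y^2\,ds\,ds'.$$
The spectral measure of $g$ has no atoms. By Wiener's theorem, this quantity tends to $0$ as $\tau\to\infty$.

Put $e_s=V(s)^*\Pi e$, where the adjoint is taken in $L^2$. This is a smooth curve in $H^\infty$. It is orthogonal to $Q'$, so $\partial_se_s=Be_s$. For $w\in Y$ we have $\langle w,e_s\rangle=\langle U(s)w,e\rangle$. Integration by parts in $s$ gives
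$$\langle w,e\rangle^2+2\int_0^\tau\Big(1-\frac s\tau\Big)\langle w,e_s\rangle\langle w,Be_s\rangle\,ds=\frac1\tau\int_0^\tau\langle U(s)w,e\rangle^2ds.$$

Given $\eta'>0$, take $\tau$ large. Replace the integral on the left by a fine Riemann sum, and absorb its nonnegative coefficients into the functions $e_s$. Then approximate these functions in $H^3$ by elements of $C_c^\infty$. We obtain finitely many $f_j\in C_c^\infty$ with
$$\langle w,e\rangle^2+2\sum_j\langle w,f_j\rangle\langle w,Bf_j\rangle\le\eta'\|w\|_X^2\qquad(w\in Y).\tag{13}$$

**Compactness.** The map $w\mapsto\langle x\rangle^{-(1+\alpha)/2}w$ is compact from $X$ to $L^2$. Expand its values in an orthonormal basis of $L^2$ contained in $C_c^\infty$. This gives $e^1,\dots,e^d\in C_c^\infty$ with
$$\|w\|_{\rm loc}^2\le\sum_{i=1}^d\langle w,e^i\rangle^2+\frac\eta2\|w\|_X^2.$$
Apply (13) to each $e^i$ with $\eta'=\eta/(2d)$, and add. ∎

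## 6. Proof of Theorem 1

In this section $Q,L,B,Y$ without subscripts refer to the speed $c_0$.

### Step 1. Modulation and the Lyapunov functional

Since $\langle S,Q\rangle\ne0$, the implicit function theorem gives a decomposition
$$u(t,\cdot+a)=Q_c+w,\qquad\langle w,Q_c\rangle=\langle w,Q_c'\rangle=0.$$
It persists as long as $\|w\|+|c-c_0|$ stays below a fixed small constant. This quantity is continuous in time and is initially $O(\varepsilon)$. The parameters are $C^1$ because $u\in C^1_tH^{-3}$.

Conservation of mass gives $P(Q_c)+P(w)=P(u(0))$, and hence $|c-c_0|\lesssim\varepsilon+\|w\|^2$.

The profile $Q_c$ is a critical point of $Z_c=E+cP$. Therefore, with $c=c(t)$,
$$\tfrac12\langle L_cw,w\rangle-\tfrac16\int w^3=Z_c(u(t))-Z_c(Q_c)\le Z_c(u(0))-Z_c(Q_c)\lesssim\varepsilon^2+|c-c_0|^2.$$
By (5) and (12),
$$\|w\|_X^2\lesssim\varepsilon^2+\|w\|^4+\|w\|\,\|w\|_X^2.$$
A continuity argument shows that the decomposition is global and that the first bound in (3) holds.

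The remainder solves
$$w_t=\partial_x\big(L_cw-\tfrac12w^2\big)+(\dot a-c)\,\partial_x(Q_c+w)-\dot c\,S_c.\tag{14}$$
Differentiating the orthogonality conditions gives
$$\dot c\,\big(\langle S_c,Q_c\rangle-\langle w,S_c\rangle\big)=\tfrac12\langle w^2,Q_c'\rangle,$$
$$(\dot a-c)\big(\|Q_c'\|^2-\langle w,Q_c''\rangle\big)=\langle w,(Q_c')^2\rangle-\tfrac12\langle w^2,Q_c''\rangle-\dot c\,\langle w,S_c'\rangle.$$
By the decay estimates of Section 2,
$$|\dot c|\lesssim\|w\|_{\rm loc}^2,\qquad \dot a-c=\frac{\langle w,(Q')^2\rangle}{\|Q'\|^2}+O(\varepsilon\|w\|_{\rm loc})=O(\|w\|_{\rm loc}).\tag{15}$$
In particular, $\dot a\ge(\beta+c_0)/2$ for small $\varepsilon$.

For fixed $f\in C_c^\infty$, equations (14) and (15) give
$$\frac d{dt}\langle w,f\rangle=\langle w,Bf\rangle+O_f(\varepsilon\|w\|_{\rm loc}).\tag{16}$$

### Step 2. The weighted mass of the remainder

Let $y\in C^1$ satisfy $\dot y\ge\beta/2$, and let $\kappa$ be a constant. Put
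$$\Psi=\Phi_A(x+a-y)+\kappa,\qquad z=\Psi_x^{1/2}w.$$
We claim that
$$\frac d{dt}\int\Psi w^2\le-K_A\big(w(\cdot+y-a)\big)-\dot y\|z\|^2+\tfrac23\int wz^2+\mathcal E,\tag{17}$$
where
$$\mathcal E=\int(\Psi_xQ_c-\Psi Q_c')w^2+2(\dot a-c)\langle\Psi w,Q_c'\rangle-2\dot c\,\langle\Psi w,S_c\rangle.$$

For smooth $u$ this is an identity, obtained by multiplying (14) by $2\Psi w$. For an energy solution, expand $w^2=(u(\cdot+a)-Q_c)^2$. The term quadratic in $u$ is controlled by (11) and conservation of mass. The other terms can be differentiated using the weak form of (1). For fixed values of the parameters and their derivatives, the resulting upper bound is continuous in $u(t)\in X$. It equals the right side of (17) when $u(t)$ is smooth, and therefore always.

Now use Lemma 3, the inequality $\ell'\ge m$, and the bound $|\int wz^2|\lesssim\varepsilon\|z\|_X^2$. They give $\sigma>0$ such that, for all large $A$ and small $\varepsilon$,
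$$\frac d{dt}\int\Psi w^2\le-\sigma\|z\|_X^2+\mathcal E.\tag{18}$$
The constant $\sigma$ is independent of $A$ and $\varepsilon$.

### Step 3. A monotone functional

Take $y=a$ and $\kappa=0$, so that $\Psi=\Phi_A$ and $z=\zeta_Aw$. Note that $\|w\|_{\rm loc}\le\|z\|$.

We have $|\Psi|\le\min(|x|,CA)$ and $0\le\Psi_x\le1$. So (S1) and (15) give
$$|\mathcal E|\le(C_1+CA\varepsilon)\|w\|_{\rm loc}^2,$$
with $C_1$ independent of $A$.

Apply Lemma 5 with $\eta=\sigma/(4C_1)$. The resulting $f_j$ do not depend on $A$ or $\varepsilon$. Define
$$\mathcal J=\int\Phi_Aw^2+C_1\sum_j\langle w,f_j\rangle^2.$$
By (16) and (18),
$$\dot{\mathcal J}\le-\sigma\|z\|_X^2+C_1R(w)+C_A\varepsilon\|z\|^2.\tag{19}$$

We next compare $R(w)$ with $R(z)$. Write $o_A(1)$ for quantities tending to $0$ as $A\to\infty$, uniformly in $t$ and in small $\varepsilon$. We have $1\le\zeta_A^{-1}\le\langle x\rangle^{3/4}$, and $\zeta_A\to1$ locally uniformly. Since $\alpha>\frac12$,
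$$\|(\zeta_A^{-1}-1)\langle x\rangle^{-1-\alpha}\|+\|(\zeta_A^{-2}-1)\langle x\rangle^{-1-\alpha}\|_{L^\infty}=o_A(1).$$
Consequently $\|w\|_{\rm loc}^2=\|z\|_{\rm loc}^2+o_A(1)\|z\|^2$. Also
$$\langle w-z,g\rangle=o_A(1)\|z\|\qquad\text{whenever }|g|\lesssim\langle x\rangle^{-1-\alpha}.$$

Taking $g=f_j$ and $g=Bf_j$ gives $R(w)=R(z)+o_A(1)\|z\|^2$. Taking $g=Q_c$ and $g=Q_c'$ gives
$$|\langle z,Q\rangle|+|\langle z,Q'\rangle|\le(o_A(1)+C\varepsilon)\|z\|.$$
Thus $z$ lies within distance $(o_A(1)+C\varepsilon)\|z\|$ of $Y$ in $X$. Since $R$ is a bounded quadratic form on $X$, Lemma 5 yields
$$R(w)\le(\eta+o_A(1)+C\varepsilon)\|z\|_X^2.$$

Fix $A$ large, and then $\varepsilon_0$ small. Then (19) becomes
$$\dot{\mathcal J}\le-\tfrac\sigma2\|\zeta_Aw\|_X^2.$$
Since $|\mathcal J|\lesssim\varepsilon^2$, integration gives
$$\int_0^\infty\|w\|_{\rm loc}^2\,dt\le\int_0^\infty\|\zeta_Aw\|_X^2\,dt\lesssim\varepsilon^2.\tag{20}$$
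Multiplication by $\zeta_1/\zeta_A$ is bounded on $X$. Together with (15), this proves the second bound in (3). In particular $\dot c\in L^1$, so $c(t)$ has a limit $c_+$.

### Step 4. Convergence

Apply (18) with $y=\beta t/2+x_0$ and $\kappa=\frac12\|\zeta_A\|^2$. Then $0\le\Psi\le2\kappa$, so $|\mathcal E|\le C\|w\|_{\rm loc}^2$ uniformly in $x_0$. For $t\ge t_0$,
$$\int\Psi(t)w(t)^2\le\int\Psi(t_0)w(t_0)^2+C\int_{t_0}^\infty\|w\|_{\rm loc}^2\,ds.$$
For fixed $x_0$ and large $t$, we have $\Psi(t,x)\ge\kappa$ wherever $x+a(t)>\beta t$. Also $\int\Psi(t_0)w(t_0)^2\to0$ as $x_0\to\infty$.

Let $t\to\infty$, then $x_0\to\infty$, and finally $t_0\to\infty$. Using (20), we obtain
$$\int_{x+a(t)>\beta t}w(t,x)^2\,dx\to0.$$
Since $Q_{c(t)}\to Q_{c_+}$ in $X$, this is the asserted convergence in $L^2(x>\beta t)$.

Finally, $a(t)-\beta t\to\infty$, so $w(t)\to0$ in $L^2$ on bounded sets. As $w$ is bounded in $X$, it follows that $w(t)\rightharpoonup0$ in $X$ and $\|w(t)\|_{\rm loc}\to0$. By (15), $\dot a(t)\to c_+$. ∎
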